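# Optimal small value estimates for $\mathbb G_m$, $\mathbb G_a$ and $\mathbb G_a\times\mathbb G_m$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that integer polynomials cannot uniformly beat the exponent of Dirichlet's box principle on the multiples of a transcendental point. We prove this for $\mathbb G_m$, for $\mathbb G_a$, and, with derivatives, for $\mathbb G_a\times\mathbb G_m$. This answers the rank one case of a question of Roy. For height exponent $\beta\ge2$, it also removes the error term from his estimate for $\mathbb G_a\times\mathbb G_m$. Finally, we answer a question of Nguyen and Roy on translations by rational points.

## 1. Introduction

Roy [R1] showed that Schanuel's conjecture is equivalent to a *small value estimate* for $\mathbb G_a\times\mathbb G_m$. This is a statement about integer polynomials that are small, together with many derivatives, at many points of a finitely generated subgroup. The papers [R2, R3, R4, NR] study such estimates when there are fewer conditions than coefficients. The central question there is whether the box principle gives the true threshold.

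Write $\|P\|$ for the largest modulus of a coefficient of $P$, and put $P^{[j]}=P^{(j)}/j!$. Given $\beta$, a *sequence of size $\beta$* consists of non-zero integer polynomials $P_D$, one for each large integer $D$, with $\deg P_D\le D$ and $\|P_D\|\le\exp(D^\beta)$.

**Theorem 1.** Let $\xi\in\mathbb C^\times$ and $\sigma,\tau\ge0$ with $\sigma+\tau<1$. Take either $z_i=\xi^i$ and $\beta\ge1+\sigma$, or $z_i=i\xi$ and $\beta\ge1$. Let
$$\nu>1+\beta-\sigma-\tau .$$
If a sequence of size $\beta$ in $\mathbb Z[X]$ satisfies
$$|P_D^{[j]}(z_i)|\le \exp(-D^\nu)\qquad(1\le i\le D^\sigma,\ 0\le j<D^\tau),$$
then $\xi$ is algebraic.

**Theorem 2.** Let $\mathcal D=\partial_X+Y\partial_Y$. Let $\sigma\ge0$, $\tau>1$, $\sigma+\tau<2$, $\beta\ge2$ and
$$\nu>2+\beta-\sigma-\tau .$$
Let $(\xi,\eta)\in\mathbb C\times\mathbb C^\times$, with $\xi\ne0$ if $\sigma>0$. If a sequence of size $\beta$ in $\mathbb Z[X,Y]$ satisfies
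$$|\mathcal D^kP_D(i\xi,\eta^i)|\le\exp(-D^\nu)\qquad(1\le i\le D^\sigma,\ 0\le k<D^\tau),$$
then $\xi$ and $\eta$ are algebraic.

**Theorem 3.** Let $(\xi,\eta)\in\mathbb C\times\mathbb C^\times$ and $r_1,r_2\in\mathbb Q^\times$ with $r_2\neq\pm1$. Let $1\le\sigma<2$, $\beta>\sigma+1$ and
$$\nu>2+\beta-\sigma .$$
If a sequence of size $\beta$ in $\mathbb Z[X,Y]$ satisfies
$$|P_D(\xi+ir_1,\eta r_2^i)|\le\exp(-D^\nu)\qquad(0\le i<4\lfloor D^\sigma\rfloor),$$
then $\xi$ and $\eta$ are algebraic.

**All three bounds on $\nu$ are optimal.** Let $g$ be the number of variables, and put $\tau=0$ in Theorem 3. There are at least $\exp(cD^{g+\beta})$ polynomials of the given size. Each gives $O(D^{\sigma+\tau})$ values of modulus at most $\exp(D^{\beta+o(1)})$. So for $\nu<g+\beta-\sigma-\tau$, the box principle produces a sequence as in the theorems at every point.

The best previous bounds that I know are as follows.

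| Setting | Previous lower bound on $\nu$ | Source |
|---|---|---|
| Theorem 1, $z_i=\xi^i$ | $1+\beta-\frac5{11}\sigma-\tau$ | [R2, Thm 1.1] |
| Theorem 1, $z_i=i\xi$ | $1+\beta-\frac34\sigma-\tau$ | [R3, Thm 1.1(3)] |
| Theorem 2, $\sigma=0$ | $2+\beta-\tau+\frac{(\tau-1)(2-\tau)}{\beta+1-\tau}$ | [R4, Thm 1.1] |
| Theorem 3, $\sigma<3/2$ | $2+\beta-\sigma+\frac{(\sigma-1)(3-2\sigma)}{2+\beta-2\sigma}$ | [NR, Thm 1.1] |

Nguyen and Roy proved Theorem 3 for $\sigma=1$ and for $\sigma\ge3/2$, and asked whether it holds throughout. I know of no earlier estimate for $\mathbb G_a\times\mathbb G_m$ that gains from the multiples of an arbitrary point, as Theorem 2 does. Such multiples, together with the derivation $\mathcal D$, are the data of the conjecture in [R1].

For $m\ge2$ multiplicatively independent numbers generating a field of transcendence degree one, [R2] has the bound $1+\beta-\frac{3m-1}{m+5}\sigma-\tau$. Roy asks whether $1+\beta-m\sigma-\tau$ suffices for every $m\ge1$. Theorem 1 settles $m=1$ and improves his bound for $m=2$. Under a Diophantine condition, we come within $O(1/\beta)$ of the expected bound in every rank.

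**Theorem 4.** Let $\xi_1,\dots,\xi_m\in\mathbb C^\times$, and write $\xi^{\mathbf k}=\prod\xi_l^{k_l}$. Suppose that $|\xi^{\mathbf k}-1|\ge e^{-C\|\mathbf k\|}$ for some $C$ and all non-zero $\mathbf k\in\mathbb Z^m$. Let $\sigma>0$, $\tau\ge0$, $m\sigma+\tau<1$, $\beta\ge1+\sigma$ and
$$\nu>1+\beta-m\sigma-\tau+\frac{4m\sigma}{\beta+3}.$$
If a sequence of size $\beta$ satisfies $|P_D^{[j]}(\xi^{\mathbf i})|\le\exp(-D^\nu)$ for $0\le i_1,\dots,i_m\le D^\sigma$ and $0\le j<D^\tau$, then all the $\xi_l$ are algebraic.

Roy's exact question for $m\ge2$ remains open. So does the optimal exponent in the range $\tau<\beta<2$ allowed in [R4]. The conjecture in [R1] has more conditions than coefficients, and we prove no new case of Schanuel's conjecture.

**Method.** Let $\gamma$ be the given point, with the group written additively. We attach to most multiples $i\gamma$ a canonical algebraic zero $\alpha_D(i)$ of $P_D$. Uniqueness forces these zeros to be compatible with small changes of $D$ and with multiplication by small primes. Following a random product of primes through all scales then shows that $\gamma$ is algebraic.

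Comparing consecutive polynomials goes back to Gel'fond, and the use of $P(X^p)$ comes from [R2]. In dimension two, the zeros are found by an arithmetic bound for a Monge–Ampère integral. Their uniqueness comes from Wronskians, in the spirit of Siegel and Shidlovsky.

## 2. Conventions and a criterion

Asymptotic notation refers to $D\to\infty$. We write $A\lesssim B$ for $A\le D^{o(1)}B$. The absolute logarithmic Weil height is $h$, and $\lambda(z,w)=\log^+(1/|z-w|)$. We use three standard facts.

**(L) Liouville.** For algebraic $x\ne0$, the mean of $\log^+(1/|x'|)$ over the conjugates $x'$ of $x$ is at most $h(x)$. Hence, over any finite Galois-stable set of pairs of distinct algebraic numbers,
$$\sum\lambda(\alpha,\alpha')\le\sum\big(h(\alpha)+h(\alpha')+\log2\big).$$

**(B) Bézout.** Let $A,B$ be coprime integer polynomials in two variables, or ternary forms, of degree at most $D$ and norm $e^{O(H)}$, with $H\ge D$. Their intersection multiplicities $\mu_\alpha$ satisfy $\sum\mu_\alpha\le D^2$ and $\sum\mu_\alpha h(\alpha)\ll DH$.

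**(C)** If $A_0\ne0$ has degree at most $D$ and $A_0,\dots,A_D$ have no common factor, then $A_0$ is coprime to $\sum_{j\ge1}n_jA_j$ for some integers $0\le n_j\le D$.

Let $G$ be one of our three groups, written additively. Call two points of $G(\mathbb C)$ *$\epsilon$-close* if their difference is $\exp_G(w)$ with $|w|\le\epsilon$. A *step* is a sequence of triples of positive integers $(D,D',p)$ with $D\to\infty$, $D\le D'\le D^{1+o(1)}$ and $p\le D^{o(1)}$.

**Proposition 2.1.** Let $\gamma\in G(\mathbb C)$, $\sigma\ge0$ and $\delta>0$. For each large $D$, let $\alpha_D$ be a partially defined map from the positive integers $i\le D^\sigma$ to $G(\overline{\mathbb Q})$. Assume:

**(a)** $\alpha_D(i)$ is $\exp(-D^\delta)$-close to $i\gamma$ whenever it is defined.

**(b)** Along every step, for large $D$, the equality
$$\alpha_{D'}(pi)=p\,\alpha_D(i)$$
holds, with both sides defined, for all but at most $D^{\sigma-\delta}$ of the $i$ with $i\le D^\sigma$ and $pi\le D'^\sigma$.

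Then $\gamma\in G(\overline{\mathbb Q})$.

*Proof.* Suppose $\sigma>0$. Choose primes $p_k\in(2^{k-1},2^k]$ independently and uniformly at random. Put
$$i_k=p_1\cdots p_k,\qquad D_k=\lceil2^{k(k+1)/(2\sigma)}\rceil .$$
Then $i_k\le D_k^\sigma$. By Chebyshev's estimate and unique factorization, $i_k$ is uniformly distributed on a set of size at least $c^k2^{k(k+1)/2}/k!=D_k^{\sigma-o(1)}$.

For any choice of the primes, $(D_k,D_{k+1},p_{k+1})$ is a step. Conditioning on $p_{k+1}$, we see that
$$\alpha_{D_{k+1}}(i_{k+1})=p_{k+1}\alpha_{D_k}(i_k)\tag{2.1}$$
fails with probability at most $D_k^{-\delta+o(1)}$. This is summable. So for some choice of the primes, (2.1) holds for all large $k$. If $\sigma=0$, the same holds with $D_k=k$ and $p_k=i_k=1$, because $D^{-\delta}<1$.

By (a), $\alpha_{D_k}(i_k)=i_k\gamma+\exp_G(w_k)$ with $p_{k+1}w_k\to0$. Since $\exp_G$ is injective near $0$, (2.1) gives $w_{k+1}=p_{k+1}w_k$ for large $k$. Thus $|w_k|$ is eventually non-decreasing and tends to $0$. Hence $w_k=0$ for large $k$, so $i_k\gamma$ is algebraic, and so is $\gamma$. ∎

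## 3. Dimension one

Assume the hypotheses of Theorem 1, and suppose that $\xi$ is transcendental. Put
$$H=D^\beta,\quad L=D^\nu,\quad T=\lceil D^\tau\rceil,\quad N=\lfloor D^\sigma\rfloor,\quad K=\frac{DH}{TL}.$$
Then $\nu>\beta$, $NH/L\ll K$, and $K\le D^{\sigma-2\delta}$ for a small fixed $\delta>0$.

Let $Q\in\mathbb Z[X]$ be non-zero with $\deg Q\lesssim D$ and $\log\|Q\|\lesssim H$. Let $t_\alpha$ be the multiplicity of a root $\alpha$. Then $\sum t_\alpha h(\alpha)\lesssim H$, so (L) gives
$$\sum_{\alpha\ne\alpha'}t_\alpha t_{\alpha'}\big(\lambda(\alpha,\alpha')+1\big)\lesssim DH.\tag{3.1}$$
We also use the inequality $\min\{\lambda(z,\alpha),\lambda(z,\alpha')\}\le\lambda(\alpha,\alpha')+1$.

The first lemma deals with possible clustering of the points $z_i$.

**Lemma 3.1.** There are $x_0\ge0$ and $\omega_1,\dots,\omega_N\in\mathbb C$ such that $|z_i-z_j|>2e^{-x_0}$ for $1\le i<j\le N$, and such that the numbers
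$$e_i=\sum_{\alpha\ne\omega_i}t_\alpha\min\{\lambda(z_i,\alpha),x_0\}$$
satisfy $\sum_{i\le N}e_i\lesssim NH$.

*Proof.* In the additive case take $x_0=O(1)$. In the multiplicative case with $|\xi|\ne1$ take $x_0=O(N)$. In both cases $e_i\le x_0\deg Q\lesssim H$ for any $\omega_i$.

In the remaining case, choose $1\le q\le N$ minimizing $|\xi^q-1|$, and write the minimum as $3e^{-x_0}$. This gives the separation. There is a root of unity $\zeta$, of order $q'\mid q$, with $|\xi-\zeta|\le5e^{-x_0}$. Put $\omega_i=\zeta^i$. Then
$$\min\{\lambda(z_i,\alpha),x_0\}\le\lambda(\omega_i,\alpha)+\log(6N).$$
Each $q'$-th root of unity occurs at most $2N/q'$ times among the $\omega_i$. Finally, (L) gives $\sum_{\omega^{q'}=1}\sum_{\alpha\ne\omega}t_\alpha\lambda(\omega,\alpha)\lesssim q'H$. ∎

Call a root $\alpha$ of $Q$ *$\ell$-attached* to $z_i$ if
$$t_\alpha\ge T/\ell\qquad\text{and}\qquad t_\alpha\lambda(z_i,\alpha)\ge L/\ell .$$

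**Lemma 3.2.** Let $\ell=D^{o(1)}$. The number of $i\le N$ with two $\ell$-attached roots is $\lesssim K$.

*Proof.* Discard the $\lesssim K$ indices with $e_i\ge L/\ell$. Let $\alpha\ne\alpha'$ be attached to a remaining $z_i$, labelled so that $\alpha\ne\omega_i$. Then $\lambda(z_i,\alpha)>x_0$, so $\alpha$ determines $i$. The pair $(\alpha,\alpha')$ contributes at least $TL/\ell^2$ to (3.1). ∎

**Lemma 3.3.** Let $Q=P_D$ and $\ell=(\log D)^2$. The number of $i\le N$ with no $\ell$-attached root is $\lesssim K$.

*Proof.* Discard the $\lesssim K$ indices with $e_i\ge L/4$. Let $i$ be a remaining index with no attached root. Put $R=L/T$ and
$$m_i(x)=\sum_{\lambda(z_i,\alpha)>x}t_\alpha .$$
Let $m_i^*(x)$ be the largest term of this sum, or $0$ if the sum is empty.

By Taylor's formula, $|P_D|\le e^{-L+o(L)}$ on the circle $|z-z_i|=e^{-R}$. The leading coefficient of $P_D$ has modulus at least $1$, so Jensen's formula gives $\int_0^Rm_i\ge L-o(L)$.

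Since no root is attached, $m_i^*(x)\le\min\{D,L/(\ell x)\}$ on $(0,R]$. Hence $\int_0^Rm_i^*=o(L)$. Also $\int_0^{x_0}(m_i-m_i^*)\le e_i<L/4$. Therefore $x_0<R$ and $\int_{x_0}^R(m_i-m_i^*)\ge L/2$. By Cauchy–Schwarz,
$$\int_{x_0}^R(m_i-m_i^*)^2\,dx\ge TL/4.$$

The integrand is at most $\sum t_\alpha t_{\alpha'}$, taken over ordered pairs of distinct roots within $e^{-x}$ of $z_i$. For $x>x_0$, a given pair occurs for at most one $i$, and only if $x\le\lambda(\alpha,\alpha')+1$. Summing over $i$ and applying (3.1) proves the lemma. ∎

**Proof of Theorem 1.** Let $\alpha_D(i)$ be the $(\log D)^2$-attached root of $P_D$ at $z_i$, whenever there is exactly one. It is defined for all but $\lesssim K$ indices, and
$$\lambda(z_i,\alpha_D(i))\ge D^{\nu-1}/(\log D)^2.\tag{3.2}$$
This gives (a) for small $\delta$. In the multiplicative case we use here that $\nu-1>\sigma$ and $\log|z_i|=O(D^\sigma)$.

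Given a step, let $Q=P_D(X)P_{D'}(X^p)$ in the multiplicative case, and $Q=P_D(X)P_{D'}(pX)$ in the additive case. Suppose that $\alpha_D(i)$ and $\alpha_{D'}(pi)$ are defined. Let $\alpha'$ be the point nearest to $z_i$ whose $p$-th power, respectively $p$-th multiple, is $\alpha_{D'}(pi)$.

Then $\alpha'$ is a root of the second factor of $Q$, with the multiplicity that $\alpha_{D'}(pi)$ has in $P_{D'}$. By (3.2),
$$\lambda(z_i,\alpha')\ge\tfrac12\lambda(z_{pi},\alpha_{D'}(pi)).$$
So $\alpha'$ and $\alpha_D(i)$ are both $2(\log D')^2$-attached to $z_i$ as roots of $Q$. By Lemma 3.2 they coincide for all but $\lesssim K$ indices. This proves (b), and Proposition 2.1 contradicts the transcendence of $\xi$. ∎

**Proof of Theorem 4.** The points $\xi^{\mathbf i}$ are separated as in Lemma 3.1 with $x_0=O(N)$. So every $e_{\mathbf i}$ is $\lesssim H$, and the proofs of Lemmas 3.2 and 3.3 apply with no index discarded. Put $\kappa=1+\beta-\tau-\nu$. The argument above with $p=1$ shows that $\alpha_{2D}(\mathbf i)=\alpha_D(\mathbf i)$ for all but $\lesssim D^\kappa$ indices in $[0,D^\sigma]^m$.

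By hypothesis, we can choose $\theta$ with
$$\frac{\max\{\kappa,0\}}{m\sigma}<\theta<\frac{\beta-1}{\beta+3}.$$
Double $D$ repeatedly until it reaches $D^{1/\theta}$. The total number of exceptional indices is $o(D^{m\sigma})$. So for each $l$, there are indices $\mathbf i$ and $\mathbf i+\mathbf e_l$ in the original box whose attached roots $\alpha,\alpha'$ never change.

Both are roots of $P_D$. Hence $\omega_D=\alpha'/\alpha$ satisfies $\deg\omega_D\le D^2$ and $\deg(\omega_D)h(\omega_D)\ll D^{1+\beta}$. By (3.2) at the last scale, and since $\nu>\beta$,
$$|\xi_l-\omega_D|\le\exp(-D^{(\beta-1)/\theta}).$$
If $\omega_D\ne\omega_{D+1}$, then (L) gives $\lambda(\omega_D,\omega_{D+1})\ll D^{\beta+3}$. This is impossible for large $D$. So $\omega_D$ is eventually constant and equal to $\xi_l$. ∎

## 4. An arithmetic energy inequality

Normalize $dd^c$ so that $dd^c\log|z|$ is the unit mass at $0\in\mathbb C$. For vectors, $|\cdot|$ is the Euclidean norm.

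**Proposition 4.1.** Let $D\ge2$ and $H\ge D^2$. Let $F=(F_1,\dots,F_r)\ne0$ consist of $r\le e^H$ polynomials in $\mathbb Z[X,Y]$ of degree at most $D$ and norm at most $e^H$. Then, with an absolute implied constant,
$$\int_{\{F\ne0\}}\log^+\frac1{|F|}\;\big(dd^c\log|F|\big)^2\ll D^2H .$$

*Proof.* Let $\mathbb E$ denote expectation over independent standard complex Gaussians. For one such variable $\zeta$, Jensen's formula gives $\mathbb E\log|\zeta-c|\ge\mathbb E\log|\zeta|>-1$ for all $c\in\mathbb C$. Integrating one variable at a time, we get
$$\mathbb E\log|\Psi|\ge-\deg\Psi\tag{4.1}$$
for every non-zero integer polynomial $\Psi$.

Homogenize the $F_k$ in degree $D$. Write $F_k=QG_k$, where the integer forms $G_k$ have degree $d$ and no common factor. By Gel'fond's inequality, $\|G_k\|\le e^{O(H)}$. If $d=0$ the integral vanishes, so assume $d>0$.

For generic $u,v\in\mathbb C^r$, the curves $u\cdot G=0$ and $v\cdot G=0$ meet in $d^2$ points, counted with multiplicity. These are of two kinds.

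- The common zeros $\alpha$ of the $G_k$ occur with Galois-invariant multiplicities $\mu_\alpha$ that do not depend on $(u,v)$.
- The remaining points $b$ avoid the curve $X_0Q=0$, by a dimension count. Write them as $b=(1,x,y)$.

For a generic form $R$ of degree $D$, let $\mathcal N(R)$ be the primitive integer polynomial proportional to $\prod R(\alpha)^{\mu_\alpha}$. Poisson's product formula and Gauss's lemma give
$$\operatorname{Res}(u\cdot G,v\cdot G,R)=\mathcal N(R)\,\Phi(u,v,R).$$
Here $\Phi$ has integer coefficients, and for generic $u,v$ we have $\Phi(u,v,R)=c(u,v)\prod_bR(b)$ with $c(u,v)\ne0$.

The polynomial $\Phi(u,v,w\cdot F)$ is non-zero and has degree at most $3D^2$. So (4.1) gives
$$\mathbb E\log|\Phi(u,v,w\cdot F)|\ge-3D^2.$$
Now let $\ell$ be a Gaussian linear form. The resultant in degrees $(d,d,1)$ has multidegree $(d,d,d^2)$ and length $e^{O(D^2\log D)}$. Using (4.1) again,
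$$\mathbb E\log|\Phi(u,v,\ell^D)|=D\,\mathbb E\log|\operatorname{Res}(u\cdot G,v\cdot G,\ell)|-\mathbb E\log|\mathcal N(\ell^D)|\le O(D^2H).$$
Subtract these two estimates and integrate over $w$ and $\ell$. This gives
$$\mathbb E\sum_b\log\frac{|b|^D}{|F(b)|}\le O(D^2H).$$

There are at most $D^2$ terms, and each is at least $\log^+(1/|F(b)|)-O(H)$. By Crofton's formula, the expected counting measure of the points $b$ is $(dd^c\log|F|)^2$ on $\{F\ne0\}$. The result follows. ∎

## 5. Proof of Theorem 2

Let $G=\mathbb G_a\times\mathbb G_m$ and $\gamma=(\xi,\eta)$. Choose $1<\tau_0<\tau$ and $\nu_0<\nu$ with $\nu_0>2+\beta-\sigma-\tau_0$. In this section put
$$P=P_D,\quad H=D^\beta\log D,\quad T=\lfloor D^{\tau_0}\rfloor,\quad L=D^{\nu_0},\quad K=\frac{D^2H}{TL}.$$
Then $\nu_0>\beta$, and for a small fixed $\delta>0$,
$$D=o(T),\qquad T\le D^2,\qquad D^2\log D\le H=o(L),\qquad K\le D^{\sigma-2\delta}.$$

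The *chart at* $(x,y)\in G(\mathbb C)$ is $(s,u)\mapsto(x+s,\,ye^s(1+u))$. In it, $\mathcal D=\partial_s$, and $P$ becomes
$$f(s,u)=\sum_{j\le D}f_j(s)u^j=\sum_{k,j}c_{kj}s^ku^j,\qquad c_{kj}=\frac{\mathcal D^k(Y^j\partial_Y^jP)(x,y)}{k!\,j!}.$$
Call $(x,y)$ *moderate* if $|x|+\big|\log|y|\big|\le D$. As $\sigma<1$, this includes all points that are $O(1)$-close to some $i\gamma$ with $i\le D^\sigma$.

At a moderate point, $|f|\le e^{O(H)}$ for $|s|,|u|\le3$. Taylor's formula then gives the following, for $|s_0|,|u_0|\le1$ and $V>0$.

**(T)** If $|\partial_s^kf(s_0,u_0)|\le e^{-V}$ for all $k<n$, then $|f(s,u_0)|\le e^{-V+O(H)}$ whenever $|s-s_0|\le e^{-V/n}$.

Define subsets of $G(\mathbb C)$ by
$$\mathcal U_D=\{|\mathcal D^kP|<e^{-L}\text{ for all }k<5T\},\qquad \mathcal Z_D=\{\mathcal D^kP=0\text{ for all }k<5T\}.$$
For $i\le D^\sigma$, let $\Omega_D(i)$ be the connected component of $\mathcal U_D$ containing $i\gamma$. We will show that most of these components contain exactly one point of $\mathcal Z_D$.

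### 5.1. The components are small

**Lemma 5.1.** Fix $0<c\le1/2$. For large $D$, the set $\Omega_D(i)$ lies in $\{|s|,|u|<c\}$ in the chart at $i\gamma$.

*Proof.* Otherwise there is a path $\Gamma\subset\mathcal U_D$ in the closed polydisc, from its centre to its boundary. Write $P=\sum_{j\in J}p_j(X)Y^j$ with all $p_j\ne0$.

*Case 1: $\Gamma$ ends at $|s|=c$.* For $k\in J$, put $q_k(w)=\prod_{l\in J\setminus\{k\}}(w-l)$. Then
$$q_k(\mathcal D)P=\sum_{j\in J}A_{kj}(X)Y^j,\qquad A_{kj}=q_k(j+\partial_X)p_j .$$
Let $\Delta=\det(A_{kj})$, of degree at most $D^2+D$, and let $\Pi=\prod\|p_j\|$.

On $\Gamma$ we have $|A_{kj}|\le\|p_j\|e^{O(D\log D)}$ and $|q_k(\mathcal D)P|\le e^{-L+O(H)}$. Since each $\|p_j\|\ge1$, Cramer's rule gives $|\Delta|\le e^{-L+O(H)}\Pi$ on $\Gamma$. Interpolate at $D^2+D+1$ points of $\Gamma$ whose values of $|s|$ are equally spaced in $[0,c]$. This yields
$$|\Delta(x)|\le e^{-L+O(H)}\Pi\qquad(|x|\le D^8).\tag{5.1}$$

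Choose $x_1\in[-D^8,D^8]$ at distance at least $D^5$ from all roots of all the $p_j$. Then
$$|p_j(x_1)|\ge\|p_j\|e^{-O(D\log D)},\qquad |p_j^{(l)}(x_1)|\le D^{-4l}|p_j(x_1)|.$$
The operator $q_k(j+\partial)/q_j(j)$ equals
$$\prod_{l\ne j}\Big(1+\frac{\partial}{j-l}\Big)\ \text{ if }k=j,\qquad \frac{\partial}{j-k}\prod_{l\ne j,k}\Big(1+\frac{\partial}{j-l}\Big)\ \text{ if }k\ne j.$$
Hence $A_{kj}(x_1)=q_j(j)p_j(x_1)\big(\delta_{kj}+O(D^{-3})\big)$. Since $|q_j(j)|\ge1$, we get $|\Delta(x_1)|\ge e^{-O(H)}\Pi$, which contradicts (5.1).

*Case 2: $\Gamma$ ends at $|u|=c$.* Put $r=e^{-L/T}$, and cover $|s|\le c$ by $n=O(r^{-2})$ discs of radius $r/2$. Take $(D+1)n$ points of $\Gamma$ whose values of $|u|$ are equally spaced in $[0,c]$. At least $D+1$ of them have their $s$-coordinates in one disc $B$. Let $u_0,\dots,u_D$ be their $u$-coordinates.

By (T), $|f(s,u_k)|\le e^{-L+O(H)}$ for all $s\in B$ and all $k$. With $d=\max J$, the leading coefficient of $f$ in $u$ is $p_d(i\xi+s)\eta^{id}e^{ds}$. By Lagrange's formula, its modulus on $B$ is at most
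$$e^{-L+O(H)+O(DL/T)}=e^{-L+o(L)}.$$
Cauchy's inequality on $B$ now shows that the leading coefficient of $p_d$ has modulus at most $e^{-L+o(L)}$. But it is a non-zero integer. ∎

If $\sigma>0$, take $c<|\xi|/2$. Then the components $\Omega_D(i)$ are pairwise disjoint.

### 5.2. Regular zeros

Let $Z(t,\kappa)$ be the set of $\alpha\in G(\mathbb C)$ in whose chart $c_{kj}=0$ for all $k<t$ and $j<\kappa$.

**Lemma 5.2.** For $t\ge2D$ and $\kappa\ge1$, the set $Z(t,\kappa)$ is a finite Galois-stable set of algebraic points. Moreover
$$t\kappa\,|Z(t,\kappa)|\le2D^2,\qquad\sum_{\alpha\in Z(t,\kappa)}\big(H+Dh(\alpha)\big)\ll\frac{D^2H}{t\kappa}.$$

*Proof.* Dividing $P$ by a power of $Y$ does not change $Z(t,\kappa)$, so assume $Y\nmid P$. Up to scalars, $Y$ is the only irreducible polynomial $Q$ that divides $\mathcal DQ$. So an irreducible factor of $P$ of multiplicity $e$ does not divide $\mathcal D^eP$.

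By (C), $P$ is coprime to a combination of $\mathcal DP,\dots,\mathcal D^DP$ of norm $e^{O(H)}$. At $\alpha\in Z(t,\kappa)$, both polynomials lie in the ideal $(s^{t-D},u^\kappa)$. So $\mu_\alpha\ge t\kappa/2$. Now apply (B). ∎

Call $(t,\kappa)$ *dyadic* if $t\in\{T,2T,4T,\dots\}$ and $\kappa\in\{1,2,4,\dots\}$. For such a pair put
$$Z^*(t,\kappa)=Z(\lceil t/2\rceil,\lceil\kappa/2\rceil)\setminus Z(t,\kappa).$$
This set is empty unless $t\kappa\le8D^2$. For $\alpha\in Z^*(t,\kappa)$, define the following data in the chart at $\alpha$.

- Let $j_0<\kappa$ be least such that $f_{j_0}$ has order less than $t$ at $0$. Let $k_0$ be that order.
- Let $E$ be the span of the $f_j$ with $j<10\kappa$, and let $n=\dim E\le\min\{10\kappa,D+1\}$. Let $(f_j)_{j\in J}$ be the lexicographically first basis of $E$ among these functions.
- For a set $I$ of $n$ non-negative integers, put $M(I)=\det(c_{kj})_{k\in I,\,j\in J}$.
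- Let $I_0$ be the set of the $n$ orders at $0$ of the non-zero elements of $E$.

An echelon basis shows that $M(I_0)\ne0$. It also shows that $I_0$ has strictly the smallest sum among the sets $I$ with $M(I)\ne0$. Put
$$\mathfrak d(\alpha)=H+\log^+\frac1{|c_{k_0j_0}|}+\frac1\kappa\log^+\frac1{|M(I_0)|}.$$

The elements of $E$ satisfy a linear differential equation of order $(D+1)^2$ with constant coefficients. So $k_0$ and the elements of $I_0$ are less than $(D+1)^2$. The formula for $c_{kj}$ then gives
$$h(c_{k_0j_0})\ll H+Dh(\alpha),\qquad h(M(I_0))\ll\kappa\big(H+Dh(\alpha)\big).$$
The indices $j_0,k_0,J,I_0$ are constant on Galois orbits. Therefore (L) and Lemma 5.2 give
$$\sum_{\alpha\in Z^*(t,\kappa)}\mathfrak d(\alpha)\ll\frac{D^2H}{t\kappa}.$$

Call $\alpha\in\mathcal Z_D$ *regular* if
$$\mathfrak d(\alpha)\le\frac{TL}{t\kappa\log D}\tag{5.2}$$
for every dyadic pair with $\alpha\in Z^*(t,\kappa)$. There are $O(\log^2D)$ relevant pairs. Hence **the number of irregular points of $\mathcal Z_D$ is $\lesssim K$.**

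### 5.3. A regular zero is alone in its component

Fix a regular, moderate $\alpha\in\mathcal Z_D$ and work in its chart. For $|s|,|u|<1$ put
$$\rho(s,u)=\max\ \min\{t\log(1/|s|),\ \kappa\log(1/|u|)\},$$
where the maximum is over the dyadic pairs with $\alpha\in Z(t,\kappa)$. These pairs include $(T,1)$, and they all satisfy $t\kappa\le2D^2$. The function $\rho$ is continuous with values in $(0,\infty]$, and is infinite only at the origin.

**Lemma 5.3.** For large $D$, if $(s_0,u_0)\ne(0,0)$ and $\Lambda=\rho(s_0,u_0)\ge L/10$, then
$$\max_{k<5T}|\partial_s^kf(s_0,u_0)|>e^{-10\Lambda}.$$

*Proof.* Put $a=\log(1/|s_0|)$ and $b=\log(1/|u_0|)$, allowing the value $\infty$. Both are at least $\Lambda/(2D^2)$, which tends to infinity.

Let $(t,\kappa)$ be the least dyadic pair with $ta>\Lambda$ and $\kappa b>\Lambda$. The definition of $\rho$ shows that $\alpha\notin Z(t,\kappa)$. A pair $(t_1,\kappa_1)$ attaining the maximum has $t\le2t_1$ and $\kappa\le2\kappa_1$. So $\alpha\in Z^*(t,\kappa)$, and we use the data of §5.2 for this pair.

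By minimality, either $t=T$ or $ta\le2\Lambda$. Likewise, either $\kappa=1$ or $\kappa b\le2\Lambda$. By (5.2),
$$\kappa H\le\kappa\,\mathfrak d(\alpha)=o(\Lambda T/t).\tag{5.3}$$
In particular, $\mathfrak d(\alpha)=o(b)$.

Let $\psi(s)=\sum_{j<10\kappa}u_0^jf_j(s)\in E$. Its coefficient of $s^{k_0}$ is
$$\psi_{k_0}=u_0^{j_0}\big(c_{k_0j_0}+O(e^{O(H)-b})\big).$$
Therefore
$$|\psi_{k_0}|\ge e^{-3\Lambda}.\tag{5.4}$$

Suppose that the lemma fails, and put $r=e^{-2\Lambda/T}$. For $|s|\le1$ we have $|f(s,u_0)-\psi(s)|\le e^{-10\Lambda+O(H)}$. So (T) gives
$$|\psi(s)|\le e^{-9\Lambda}\qquad(|s-s_0|\le r).\tag{5.5}$$

If $|s_0|\le r/2$, then $t=T$. Cauchy's inequality gives $|\psi_{k_0}|\le e^{-9\Lambda}(2/r)^T=2^Te^{-7\Lambda}$, contradicting (5.4). So $|s_0|>r/2$, and hence $ta\le2\Lambda+T$.

Let $\vartheta=s\,d/ds$, and consider the Wronskian
$$W=\det(\vartheta^lf_j)_{0\le l<n,\ j\in J}.$$
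Let $W_l$ be the same determinant with row $l$ replaced by $(c_{k_0j})_{j\in J}$. By Cramer's rule,
$$\psi_{k_0}W=\sum_{l<n}W_l\,\vartheta^l\psi .\tag{5.6}$$

Let $S$ be the sum of the elements of $I_0$. Expanding by Cauchy–Binet in the minors $M(I)$ shows two things.

- $W=s^S\omega(s)$, where $\omega$ is entire and $\omega(0)$ is $M(I_0)$ times a non-zero integer Vandermonde determinant.
- Each $W_l$ vanishes at $0$ to order at least $S-k_0$.

All these determinants have modulus at most $e^{O(\kappa H)}$ on the unit disc, and so does $\omega$. Schwarz's lemma and (5.6) therefore give
$$|\psi_{k_0}|\,|s|^{k_0}\,|\omega(s)|\le e^{O(\kappa H)}\max_{l<n}|\vartheta^l\psi(s)|\qquad(|s|\le1).$$

Now let $|s-s_0|\le r/4$. Then $|s|\ge|s_0|/2$, so $|s|^{k_0}\ge e^{-2\Lambda-o(\Lambda)}$. By (5.5) and Cauchy's inequalities, for $l\le D$,
$$|\vartheta^l\psi(s)|\le e^{-9\Lambda}(2D/r)^D=e^{-9\Lambda+o(\Lambda)},$$
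because $D=o(T)$. Together with (5.3) and (5.4), this shows that $|\omega|\le e^{-3\Lambda}$ on the disc $|s-s_0|\le r/4$.

Apply Hadamard's three circles theorem with centre $s_0$ and radii $r/4<|s_0|<1/2$. The weight of the inner circle is
$$\frac{a-\log2}{2\Lambda/T+\log2}\ge\frac{aT}{3\Lambda}>\frac T{3t}.$$
So $\log|\omega(0)|\le-\Lambda T/t+O(\kappa H)$. On the other hand, $\log|\omega(0)|\ge\log|M(I_0)|\ge-\kappa\,\mathfrak d(\alpha)$. This contradicts (5.3). ∎

**Corollary 5.4.** If $\Omega_D(i)$ contains a regular point $\alpha\in\mathcal Z_D$, then it contains no other point of $\mathcal Z_D$. Moreover, in the chart at $\alpha$, it lies in $\{|s|,|u|\le e^{-L/(20D^2)}\}$.

*Proof.* By Lemma 5.1, $\alpha$ is moderate. The set $\{\rho\ge L/10\}$ is a compact neighbourhood of $\alpha$ inside the stated polydisc. By Lemma 5.3, its boundary misses $\mathcal U_D$, so it contains $\Omega_D(i)$. By the same lemma, $\alpha$ is its only point in $\mathcal Z_D$. ∎

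Define $\alpha_D(i)$ to be this point, whenever it exists. It is algebraic by Lemma 5.2. Condition (a) of Proposition 2.1 holds for small $\delta$, because $\nu_0>2$.

### 5.4. Existence and compatibility

Fix a step $(D,D',p)$, and let $T',L'$ be the parameters for $D'$. Let $F$ be the family consisting of
$$\mathcal D^kP_D\quad(k<5T)\qquad\text{and}\qquad(\mathcal D^kP_{D'})(pX,Y^p)\quad(k<5T').$$
These polynomials have degree $\lesssim D$ and logarithmic norm $\lesssim H$.

Let $i\le D^\sigma$ with $pi\le D'^\sigma$, and use the chart at $i\gamma$. Each member of $F$ is bounded by $e^{o(L)}$ for $|s|,|u|\le3$. For large $D$ we have $6T'\le D^\tau$. So by hypothesis, the $s$-derivatives of order less than $T$ of each member at the origin have modulus at most $p^T\exp(-D^\nu)\le e^{-4L'}$. By Taylor's formula, $|F|\le e^{-3L'}$ on the polydisc
$$B_i=\{|s|^T\le e^{-4L'},\ |u|\le e^{-4L'}\}.$$

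Let $\Omega_i^*$ be the component of $\{|F|<e^{-L'}\}\subset G(\mathbb C)$ containing $B_i$. By connectedness,
$$\Omega_i^*\subset\Omega_D(i),\qquad p\,\Omega_i^*\subset\Omega_{D'}(pi).$$

Suppose that $F$ has no zero in $\Omega^*_i$. Put $\varphi=\log|F|$ and
$$\chi=\tfrac14\max\{T\log|s|,\ \log|u|,\ -4L'\}-L'.$$
We use the comparison principle [BT]: if $\varphi,\chi$ are bounded plurisubharmonic functions on a bounded open subset of $\mathbb C^2$, with $\liminf(\varphi-\chi)\ge0$ at the boundary, then
$$\int_{\{\varphi<\chi\}}(dd^c\chi)^2\le\int_{\{\varphi<\chi\}}(dd^c\varphi)^2 .$$

By Lemma 5.1, $\Omega_i^*$ is relatively compact and $\chi\le-L'=\varphi$ on its boundary. On $B_i$ we have $\chi=-2L'>\varphi$. The measure $(dd^c\chi)^2$ has mass $T/16$ and is supported in $B_i$. Hence
$$\int_{\Omega_i^*}\log^+\frac1{|F|}\,(dd^c\varphi)^2\ge\frac{TL'}{16}.$$
The sets $\Omega_i^*$ are disjoint. By Proposition 4.1, the number of $i$ for which $\Omega_i^*$ contains no zero of $F$ is therefore $\lesssim K$.

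For every other $i$, a zero $\alpha\in\Omega_i^*$ of $F$ satisfies
$$\alpha\in\mathcal Z_D\cap\Omega_D(i),\qquad p\alpha\in\mathcal Z_{D'}\cap\Omega_{D'}(pi).$$
The components are disjoint at each scale. So after excluding $\lesssim K$ further indices, both points are regular. Then
$$\alpha_{D'}(pi)=p\alpha=p\,\alpha_D(i).$$
This proves (b), and Proposition 2.1 gives Theorem 2. ∎

## 6. Proof of Theorem 3

We first find a Galois orbit near the given points, following the resultant method of [R4, NR]. The new step is an interpolation determinant, in the sense of Laurent, which shows that one conjugate dominates.

Put $T=\lfloor D^\sigma\rfloor$, $H=D^\beta$, $L=D^\nu/3$ and $\delta=\nu+\sigma-2-\beta>0$. Note that $D\le T$ and $DT=o(H)$. Let
$$\Theta(x_0,x_1,x_2)=(x_0,\ x_1+r_1x_0,\ r_2x_2),\qquad\gamma_i=\Theta^i(1,\xi,\eta).$$
Let $I$ be the space of ternary forms of degree $D$ vanishing at $\gamma_0,\dots,\gamma_{T-1}$. We use maximum norms and the projective distance $\|x\wedge y\|/(\|x\|\,\|y\|)$.

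We may assume $|r_2|>1$ [NR, Lemma 2.1]. The following facts then hold for large $D$.

1. [NR, Prop. 2.2 and Lemma 4.3] There is a form $P$ of degree $D$ with these properties. For $0\le j<4T$, the form $Q_j=P\circ\Theta^j$ has integer coefficients, $\|Q_j\|\le e^{2H}$, and $|P(\gamma_j)|\le\exp(-D^\nu/2)$. The forms $Q_0,\dots,Q_D$ have no common factor.
2. [NR, Prop. 3.2] There are forms $E_i$ of a common degree less than $D$, of norm $e^{O(D\log D)}$, with $E_i(\gamma_j)=\delta_{ij}$ for $0\le i,j<T$.
3. [NR, Prop. 3.4] If $\|\alpha\|=1$, then some $R\in I$ with $\|R\|\le1$ satisfies $|R(\alpha)|\ge e^{-O(T^{3/2})}\operatorname{dist}(\alpha,\{\gamma_i\}_{i<T})$.

**Step 1: a Galois orbit.** Consider the following convex set of forms of degree $D$:
$$\mathcal C=\{R_0+e^{-L}R_1:\ R_0\in I,\ \|R_0\|,\|R_1\|\le e^{3H}\}.$$
By facts 1 and 2, it contains $Q_j$ for $j\le3T$. It also contains the coprime pair $A=Q_0$, $B=\sum_{j=1}^Dn_jQ_j$ given by (C).

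If $A_0,B_0,R_0\in I$, then $z^T$ divides $\operatorname{Res}(A_0+zA_1,B_0+zB_1,R_0+zR_1)$. It suffices to check this for generic $A_0,B_0\in I$. These are coprime by fact 3, and they meet transversally at each $\gamma_i$ by fact 2. So $T$ of the factors in Poisson's formula are $O(z)$.

Schwarz's lemma now gives
$$|\operatorname{Res}(A,B,R)|\le e^{-TL+O(D^2H)}\qquad(R\in\mathcal C).$$
Write $\operatorname{Res}(A,B,R)=c\prod R(\alpha)^{\mu_\alpha}$ with $\|\alpha\|=1$. This is a non-zero integer polynomial in $R$, so $|c|\ge e^{-O(D^2\log D)}$. Put
$$a(\alpha)=\min\Big\{L,\ \log^+\frac1{\operatorname{dist}(\alpha,\{\gamma_i\}_{i<T})}\Big\}.$$
By fact 3, or by taking $R_1$ to be a monomial, there is $R_\alpha\in\mathcal C$ with $|R_\alpha(\alpha)|\ge e^{-a(\alpha)}$. Take $R=D^{-2}\sum\zeta_\alpha R_\alpha\in\mathcal C$, and average the logarithm of the resultant over $|\zeta_\alpha|=1$. Jensen's formula gives
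$$\sum\mu_\alpha a(\alpha)\ge TL-O(D^2H)\ge TL/2.$$
Comparing with (B), we find a Galois orbit $Z$ such that
$$\sum_{\alpha\in Z}a(\alpha)\gg D^\delta C_Z,\qquad\text{where }C_Z=\sum_{\alpha\in Z}\big(H+Dh(\alpha)\big).\tag{6.1}$$

**Step 2: its translates.** For $j\le3T$ we have $|Q_j(\alpha)|\le e^{-a(\alpha)+O(H)}$. By (6.1) and the product formula, $Q_j$ vanishes on $Z$. So the set
$$W=\bigcup_{0\le k<2T}\Theta^kZ$$
lies in $\{A=B=0\}$.

Let $\alpha^*\in Z$ maximize $a$. Since $a(\alpha^*)\gg D^\delta H$, the point $\alpha^*$ lies in $\mathbb C\times\mathbb C^\times$, and hence so does all of $Z$. The orbits $\Theta^kZ$ are distinct, because their mean $X$-coordinates differ. Also $h(\Theta^k\alpha)=h(\alpha)+O(|k|)$. So (B) gives
$$|Z|\le D^2/T\le D,\qquad |Z|\,h(\alpha^*)\ll H.\tag{6.2}$$

**Step 3: one conjugate dominates.** A complete intersection of two plane curves of degree $D$ imposes independent conditions on forms of degree $2D$. So there are $|W|$ monomials of degree $2D$ whose evaluation matrix on $W$ is invertible. Let $\Delta$ be its determinant, computed with representatives of norm $1$. The product formula gives
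$$\log|\Delta|\ge-2D\sum_{w\in W}h(w)\ge-O(TC_Z).$$

For $\alpha\in Z$, choose $i(\alpha)<T$ with $\gamma_{i(\alpha)}$ nearest to $\alpha$. For $T\le j<2T$, put
$$w(\alpha,j)=\Theta^{j-i(\alpha)}\alpha\in W.$$
These points are pairwise distinct. If $a(\alpha)\ge H$, then both $w(\alpha,j)$ and $w(\alpha^*,j)$ lie within $e^{-a(\alpha)+O(T)}$ of $\gamma_j$.

For each such $\alpha\ne\alpha^*$ and each $j$, subtract a suitable multiple of the row of $w(\alpha^*,j)$ from the row of $w(\alpha,j)$. The new row has entries of modulus at most $e^{-a(\alpha)+O(H)}$. The points with $a(\alpha)<H$ contribute at most $C_Z$ to $\sum a(\alpha)$. Therefore
$$\log|\Delta|\le-T\sum_{\alpha\ne\alpha^*}a(\alpha)+O(TC_Z).$$
It follows that $\sum_{\alpha\ne\alpha^*}a(\alpha)\ll C_Z$. By (6.1), $a(\alpha^*)\gg D^\delta C_Z$.

**Step 4: conclusion.** Regard $\omega_D=\Theta^{-i(\alpha^*)}\alpha^*$ as a point of $\mathbb C^2$. Let $d_D=|Z|$ be its degree, and put $h_D=d_Dh(\omega_D)$. By (6.2) and Step 3,
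$$d_D\le D,\qquad h_D\ll H,\qquad\log\frac1{|\omega_D-(\xi,\eta)|}\gg D^\delta(Hd_D+Dh_D).$$
If $\omega_D\ne\omega_{D+1}$, then (L) gives
$$\log\frac1{|\omega_D-\omega_{D+1}|}\le d_Dh_{D+1}+d_{D+1}h_D+d_Dd_{D+1}\ll\min_{n\in\{D,D+1\}}(Hd_n+Dh_n).$$
For large $D$ this contradicts the triangle inequality. So $\omega_D$ is eventually constant. It converges to $(\xi,\eta)$, which is therefore algebraic. ∎
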